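\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Tp}{\mathcal T_{poly}}
\newcommand{\Lie}{\mathcal Lie_\infty}
\newcommand{\GC}{\mathsf{GC}}
\newcommand{\dfGC}{\mathsf{dfGC}}
\newcommand{\pol}{\operatorname{pol}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\p}{\partial}
\newcommand{\sz}[1]{\langle #1\rangle}
\newcommand{\hd}[1]{\par\medskip{\bf #1}}

\begin{document}

\title{Exotic automorphisms of the Schouten algebra\\ fix the gauge class of every Poisson structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using an estimate on non-archimedean discs we prove that every graph flow of a smooth, analytic, polynomial or formal Poisson bivector on an affine space is a Poisson coboundary. Hence the Grothendieck--Teichm\"uller group acts trivially on gauge classes of ordinary Poisson structures. Its odd generators nevertheless give exotic automorphisms of the Schouten algebra in every dimension $d\geq4$.
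\end{abstract}
\maketitle

\begin{center}{\sc Contents}\end{center}
{\small
1. Introduction

2. {\bf Characteristic cochains of a graph cocycle}

3. {\bf Counterterms}

4. {\bf Polynomial, formal and analytic Poisson structures}

5. {\bf Smooth Poisson structures}

6. {\bf From flows to automorphisms}

{\sc Appendix}: {\bf Wheels and exotic automorphisms in a fixed dimension}
}

\section{Introduction}

{\bf 1.1. Statement of the results.} Let $\Tp(\R^d)$ be the Schouten algebra of polyvector fields on the ordinary, ungraded, space $\R^d$. Merkulov \cite{Me} used configuration space integrals to construct $\Lie$ automorphisms of this algebra of the form
$$
F_1=\mathrm{Id},\qquad F_m=\sum_\Gamma C_\Gamma\Phi_\Gamma\quad(m\geq2).
$$
Here $\Gamma$ runs over directed graphs with $m$ vertices and $2m-2$ edges, $\Phi_\Gamma$ is the associated polydifferential operator, and the same weights $C_\Gamma$ work for all $d$. We call any automorphism of this shape {\em universal}. It is {\em exotic} if it is not homotopic to the identity. It transforms formal Poisson bivectors $\alpha=\hbar\pi_1+\hbar^2\pi_2+\cdots$ by the rule $F(\alpha)=\sum_m\frac1{m!}F_m(\alpha,\ldots,\alpha)$. The infinitesimal versions of these transformations are Kontsevich's flows \cite{Ko1},
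$$
\dot\pi=Q_\gamma(\pi):=\Phi_\gamma(\pi,\ldots,\pi),
$$
where $\gamma$ is a degree zero cocycle in the directed graph complex $\dfGC$. The first example is the tetrahedron. We show that all these transformations are changes of coordinates.

\hd{1.1.1. Main Theorem.} {\em Let $d$ be arbitrary, and consider polyvector fields on $\R^d$ with coefficients in any one of the following classes, real or complex: smooth functions, real analytic functions, polynomials, formal power series.
\begin{itemize}
\item[(i)] For every degree zero cocycle $\gamma\in\dfGC$ with a fixed number of vertices and every Poisson bivector $\pi$ there is a vector field $Y$ with $Q_\gamma(\pi)=[\pi,Y]$.
\item[(ii)] For every universal automorphism $F$ and every formal Poisson bivector $\alpha$ there is a series of vector fields $Z=\hbar Z_1+\hbar^2Z_2+\cdots$ with $F(\alpha)=e^{\mathrm{ad}Z}\alpha$.
\end{itemize}}

No assumption is made on the rank or the singularities of $\pi$.

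\hd{1.1.2. Corollary.} {\em All stable formality morphisms in the sense of \cite{Do} assign equivalent star products to a given formal Poisson bivector on $\R^d$.}
\medskip

These statements do not come from homotopy triviality of $F$ in finite dimensions. Let $\GC$ be the complex of connected undirected graphs without loops whose vertices are at least trivalent. Every class in $H^0(\dfGC)$ is represented by a cocycle in $\GC$ made of graphs without cut vertices \cite{Wi1,DR}.

\hd{1.1.3. Theorem.} {\em {\rm(i)} If such a cocycle $\gamma$ contains a wheel, with any number of spokes, with non-zero coefficient, then $\exp\gamma$ is exotic on $\Tp(\R^d)$ for every $d\geq4$. This is detected by the third Poisson cohomology of a single linear Poisson structure.

{\rm(ii)} For every $d$, some non-zero class in $H^0(\GC)$ has a representative acting by zero on $\Tp(\R^d)$.}

\hd{1.2. Motivation and earlier work.} It was conjectured in \cite[\S1.2]{Me} that the Grothendieck--Teichm\"uller group acts non-trivially, up to homotopy, on $\Tp(\R^d)$. Willwacher proved that $H^0(\GC)\cong\mathfrak{grt}_1$, and that the odd generators $\sigma_n$ contain the $n$-wheel \cite{Wi1}. He also proved that the action is faithful in the limit $d\to\infty$ \cite{Wi2}. Dolgushev, Rogers and Willwacher \cite{DRW} identified the action of $\sigma_n$ on $H^\bullet(X,\Tp)$ with contraction by the $n$-th component of the Chern character of a variety $X$. This invariant can detect $\sigma_n$ only if $\dim X\geq n$, while Theorem 1.1.3 detects all $\sigma_n$ in dimension four.

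Whether the action can move an ordinary Poisson structure is a question going back to \cite{Ko1}. It is raised in the introduction of \cite{DRW} and in \cite[\S7]{Ki}; see also \cite{JK}. The tetrahedral flow was known to be trivial for $d=2$ \cite{Ko1} and for Nambu--Poisson brackets with $d=3,4$ \cite{BK,JSK}. No sum of graphs trivializes it as a formal consequence of the Jacobi identity \cite{BBK,Ki}. A precursor of our theorem is Duflo's observation that odd wheels act trivially on invariant polynomials of an ungraded Lie algebra \cite[\S4.6]{Ko2}. The Main Theorem settles the question on $\R^d$. We make no claim about graded Poisson structures, and we do not treat the globalized flows on general manifolds.

\hd{1.3. The method.} The flow vanishes in Darboux coordinates. This gives a solution $Y_0$ with poles, which we correct by a Hamiltonian vector field. Each divisor prescribes a polar part for the Hamiltonian, and the obstruction to realizing all these polar parts at once lies in codimension two. The disc estimate 3.3.1 kills it. The same estimate makes the construction continuous in $\pi$, which lets us glue solutions from infinitesimal balls in the smooth case.

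The cochains of \S2 are built by the usual transgression in formal geometry, which is applied to graph cocycles in \cite{DRW}. Darboux coordinates are used in a similar spirit, for regular Poisson structures, in \cite{CFW}. We also use Weinstein's splitting construction \cite{We} and Robinson's asymptotic numbers \cite{LR}. The conormal Lie algebra enters \S4 much as it enters Polishchuk's theory of Poisson blow-ups \cite{Po}.

\hd{1.4. Some notation.} Polyvector fields are functions of even variables $x_i$ and odd variables $\psi_i$. We write $\pi^j$ for the $j$-th exterior power of $\pi$, and $d_\pi=[\pi,\ ]$. In \S\S2--5 we fix a cocycle $\gamma\in\GC$ with rational coefficients, $n+1$ vertices and $2n$ edges, so $n\geq3$. The letter $N$ denotes constants depending only on $n$ and the dimension; it may change from line to line. Absolute values on abstract fields are non-archimedean and trivial on $\Q$.

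\section{Characteristic cochains of a graph cocycle}

{\bf 2.1. Charts.} {\em Coordinates} on a $\Q$-algebra $K$ are elements $x_1,\ldots,x_d$ together with commuting derivations $\p_i$ such that $\p_ix_j=\delta_{ij}$. Any $d$ elements with invertible Jacobian are again coordinates. Let $K$ be a field with coordinates, let $\cP=K[\psi]$, and let $\pi\in\cP$ be a Poisson bivector.

Let $\tau:\cP\to\cP[[\xi,\theta]]$ be the Taylor map $f\mapsto f(x+\xi,\psi+\theta)$. We give its target the $\cP$-linear Schouten bracket in $(\xi,\theta)$. Let $\mathfrak g\subset\Q[[\xi,\theta]]$ be the Lie algebra of series of order at least two, and let $S$ be the part of $\tau(\pi)$ of order at least two. Then $d_\pi+[S,\ ]$ is the unique continuous derivation which extends $d_\pi$ and commutes with $\tau$. It squares to zero, so $S$ is a Maurer--Cartan element of $(\cP,d_\pi)\hat\otimes\mathfrak g$.

A {\em chart} is an element $g=\exp[v,\ ]$ of the pro-unipotent group whose Lie algebra consists of the series
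$$
v=\sum_{i,\ |\beta|\geq2}(a^i_\beta\theta_i+b^i_\beta\psi_i)\xi^\beta,\qquad a^i_\beta,b^i_\beta\in K.
$$
Let $S^g$ be the gauge transform of $S$ to the fibre coordinates $(g\xi,g\theta)$. Its part of degree two in $\theta$, denoted $\pi^g$, is the Taylor series of the bivector $\pi$ written in the formal coordinates $g\xi$. The remaining terms have degree at most one in $\theta$. We call $g$ a {\em Darboux chart} if $\pi^g$ does not depend on $\xi$.

For other coordinates $x'$, the fibre coordinates $(\tau x'-x',\tau\psi'-\psi')$ are obtained from $(\xi,\theta)$ by a chart and a linear substitution from $GL_d(K)$. This is the reason for allowing the terms $b^i_\beta$. We may therefore view charts as systems of fibre coordinates modulo $GL_d(K)$. Their set does not depend on $x$, and every coordinate system singles out one chart. The chart of the initial coordinates is denoted by $1$.

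\hd{2.2. The cochains $Q$, $X$ and $H$.} For $f_i\in\mathfrak g$ put
$$
c(f_0,\ldots,f_n)=\Phi_\gamma(f_0,\ldots,f_n)|_{\xi=\theta=0}.
$$
The symmetric operation $\Phi_\gamma$ is a Chevalley--Eilenberg cocycle of the Schouten algebra \cite{Ko1}, and brackets with elements of $\mathfrak g$ vanish at the origin. Hence $c$ is a cocycle of $\mathfrak g$ with trivial coefficients. It is $GL_d$-invariant, and it involves only Taylor coefficients of orders between $3$ and $4n$.

Given charts $g_0,\ldots,g_k$, define a polynomial family of charts over the cube $[0,1]^k$ by $\sigma(g_0)=g_0$ and
$$
\sigma(g_0,\ldots,g_k)=g_0\exp\bigl(t_1\log(g_0^{-1}\sigma(g_1,\ldots,g_k))\bigr),
$$
where the inner family depends on $t_2,\ldots,t_k$. The gauge transform $S^\sigma$ is a Maurer--Cartan element over $\cP[t_1,dt_1,\ldots,t_k,dt_k]$. So $c(S^\sigma,\ldots,S^\sigma)$ is closed of total degree two. Its integral over the cube is a bivector $Q(g_0)$ for $k=0$, a vector field $X(g_0,g_1)$ for $k=1$, and a function $H(g_0,g_1,g_2)$ for $k=2$.

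Each face of the cube either omits one $g_i$ or is degenerate. With a suitable choice of signs, Stokes' theorem gives
\begin{equation}\label{stokes}
\begin{gathered}
d_\pi X(g_0,g_1)=Q(g_0)-Q(g_1),\\
d_\pi H(g_0,g_1,g_2)=X(g_0,g_1)+X(g_1,g_2)-X(g_0,g_2),\\
H(g_1,g_2,g_3)-H(g_0,g_2,g_3)+H(g_0,g_1,g_3)-H(g_0,g_1,g_2)=0.
\end{gathered}
\end{equation}
We have $Q(1)=Q_\gamma(\pi)$. A gauge transformation from $GL_d(K)$ changes $S^\sigma$ by a linear substitution and a term of order two, so these cochains do not depend on the coordinates.

An object is {\em regular} with respect to a subring of $K$ stable under the $\p_i$ if its coefficients lie in that subring. If $\pi$ and the charts are regular, so are $X$ and $H$.

\hd{2.3. Frames.} A {\em frame} on $K$ consists of coordinates, an absolute value, and radii $\rho_i>0$ such that $|\p_if|\leq|f|/\rho_i$ for all $f$. Give $\xi_i$ the weight $\rho_i$, and give $\psi_i,\theta_i$ the weight $1/\rho_i$. Let $\|\ \|$ be the supremum of the weighted absolute values of coefficients. Then $\|[P,P']\|\leq\|P\|\,\|P'\|$ and $\|S\|\leq\|\pi\|$. For a chart $g$, written in the coordinates of the frame, define its {\em size} and {\em defect} by
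$$
\sz g=\max(1,\|\log g\|),\qquad \df(g)=\bigl\|\pi^g-\pi^g|_{\xi=0}\bigr\|,
$$
where only terms of order at most $4n$ are counted.

Two frames with the same absolute value are {\em equivalent} if the Jacobian matrix between them is an isometry for the weighted norms. The chart of each then has size $1$ in the other. Hence they have the same charts of size $1$.

\hd{2.3.1. Lemma.} {\em If all the charts involved have size at most $L$, then
$$
\|X(g_0,g_1)\|\leq L^N\|\pi\|^n,\qquad |H(g_0,g_1,g_2)|\leq L^N\|\pi\|^{n-1}.
$$
In both bounds one factor $\|\pi\|$ may be replaced by $\max_i\df(g_i)$. In particular $X$ and $H$ vanish when all their arguments are Darboux charts. The same is true of $Q$.}

\begin{proof}
The terms of $S^\sigma$ containing some $dt_i$ have norm at most $L^N$. The other terms have norm at most $L^N\|\pi\|$. The form $c$ has norm at most one, so the two bounds follow.

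Each of the $2n$ edges of a graph uses one derivative in $\theta$. Since $2n>n+1$, in every non-zero term of $c(S^\sigma,\ldots,S^\sigma)$ some vertex carries $\pi^\sigma$. That vertex is at least trivalent, so it carries a coefficient of $\pi^\sigma$ of positive degree in $\xi$.

It remains to show that $\df(\sigma)\leq L^N\max\df(g_i)$. Let $U$ be the unipotent operator by which $g_0^{-1}g_1$ acts on truncated bivectors. The series $\pi^{g_0}$ and $\pi^{g_1}=U\pi^{g_0}$ have the same constant term. So $(U-1)\pi^{g_0}$ is bounded by the defects. Now $U^t-1$ is a polynomial in $U-1$ without constant term. This proves the claim for $k=1$, and iteration proves it in general. For the vanishing statements one can use the trivial absolute value.
\end{proof}

{\bf 2.4. Pivot charts.} Let $I$ be a sequence of $2\ell$ distinct indices. Its $j$-th {\em pivot} $p_j$ is the Pfaffian of $\pi$ on the first $2j$ indices. We regard it as a coefficient of $\pi^j/j!$ and write $\|p_j\|$ for its weighted norm. We put $p_0=1$.

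If all pivots are non-zero, Weinstein's construction gives a chart $D_I$ as follows. Suppose that $I$ begins with $1,2$, and use the bracket on $K[[\xi]]$ given by the Taylor series of $\pi$. Let $\zeta_1=\xi_1$. Let $\zeta_2$ be the solution of $\{\zeta_1,\zeta_2\}=p_1$ vanishing on $\xi_2=0$. For $i>2$ let $\zeta_i$ commute with $\zeta_1,\zeta_2$ and equal $\xi_i$ on the slice $\xi_1=\xi_2=0$. In these coordinates the bivector is the sum of a constant block and the Dirac bracket on the slice. Repeat this with the Dirac bracket, $\ell$ times in all. Finally, remove the linear part of the coordinate change, and take $b^i_\beta=0$.

After $j$ steps the entries of the remaining bivector are Pfaffians of order $2j+2$ divided by $p_j$, expanded in $\xi$ and restricted to the slice. Each step is unchanged if the bivector is multiplied by a scalar. Hence the coefficients of $D_I$ are universal polynomials over $\Q$ in the ratios $\p^\beta\mathrm{Pf}_J/p_j$, where $|J|=2j\leq2\ell$. These polynomials are equivariant under rescaling of the coordinates. It follows that $D_I$ is regular wherever $\pi$ is regular and the pivots are units, and that it is a Darboux chart if $\pi^{\ell+1}=0$. It also follows that
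\begin{equation}\label{pivot}
\|\pi^j\|\leq L\|p_j\|\ \ (j\leq\ell)\quad\Longrightarrow\quad
\sz{D_I}\leq L^N,\qquad \df(D_I)\leq L^N\|\pi^{\ell+1}\|/\|\pi^\ell\|.
\end{equation}

Call $I$ {\em maximal} if one can take $L=1$. Gaussian elimination, with a largest entry chosen at each step, shows that maximal sequences of length $2\ell$ exist whenever $\pi^\ell\neq0$. It also shows that $\|\pi^{j+1}\|/\|\pi^j\|$ is non-increasing in $j$. A {\em maximal Darboux chart} is a chart $D_I$ with $I$ maximal of length $\operatorname{rank}\pi$.

\section{Counterterms}

Fix a Darboux chart $D_0$ and put $Y_0=X(1,D_0)$. Then $d_\pi Y_0=Q_\gamma(\pi)$. For a chart $g$ and a Darboux chart $D$ put
$$
\Theta(g,D)=H(1,g,D)+H(1,D,D_0).
$$
From \eqref{stokes} and Lemma 2.3.1 we get
\begin{align}
Y_0+d_\pi\Theta(g,D)&=X(1,g)+X(g,D),\label{T0}\\
\Theta(g,D)-\Theta(g,D')&=H(g,D,D'),\label{T1}\\
\Theta(g,D)-\Theta(g',D)&=H(1,g,g')-H(g,g',D).\label{T2}
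\end{align}
Replacing $D_0$ by $D_0'$ adds $H(1,D_0,D_0')$ to $\Theta(g,D)$. Replacing the base chart $1$ by $g_0$ adds $H(1,g_0,g)-H(1,g_0,D_0)$.

\hd{3.1. Divisors.} A {\em divisor} is a discrete valuation ring $\cO$ of $K$ with the following properties. It contains $\Q$, the coordinates and the coefficients of $\pi$. It is stable under all $\p_i$. It has a uniformizer $w$ such that some $\p_iw$ is a unit.

Replacing $x_i$ by $w$ gives regular coordinates. Such coordinates form a {\em logarithmic frame} for the $w$-adic absolute value, with radius $|w|$ for $w$ and radius $1$ for the other coordinates. All logarithmic frames are equivalent. Call $\cO$ {\em invariant} if $\{w,\cO\}\subset w\cO$. This says that $\|\pi\|\leq1$ in a logarithmic frame.

A pair $(g,D)$, with $D$ a Darboux chart, is {\em admissible} at $\cO$ in either of two cases:
\begin{itemize}
\item[(a)] $g$ and $D$ are regular;
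\item[(b)] $\cO$ is invariant, $g$ is the chart of a logarithmic frame, and $D$ has size $1$ in that frame.
\end{itemize}

\hd{3.1.1. Lemma.} {\em Admissible pairs exist. The class of $\Theta(g,D)$ in $K/\cO$ is the same for all of them, and $Y_0+d_\pi\Theta(g,D)$ is regular.}

\begin{proof}
Let $\mathfrak a_j\subset\cO$ be the ideal of coefficients of $\pi^j$. It is stable under Hamiltonian vector fields. If $\cO$ is not invariant, one of these takes $w$ to a unit, so each $\mathfrak a_j$ is $0$ or $\cO$. We can then choose unit pivots and obtain a pair of type (a). If $\cO$ is invariant, a maximal Darboux chart gives a pair of type (b). Regularity follows from \eqref{T0} and Lemma 2.3.1.

Two pairs of the same type give the same class, by \eqref{T1}, \eqref{T2} and Lemma 2.3.1. Suppose that both types occur. A regular Darboux chart shows that $\tau(\mathfrak a_j)\subset\mathfrak a_j[[\xi]]$. So $\mathfrak a_j$ is stable under all $\p_i$, and again it is $0$ or $\cO$. Choose unit pivots in the coordinates of a logarithmic frame. By invariance they do not involve the index of $w$, so they have norm one and are maximal. The resulting pair has both types.
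\end{proof}

We call $h\in K$ a {\em counterterm} at $\cO$ if it lies in this class. If a divisor $\cO'$ of a larger field with the same coordinates dominates $\cO$, then $w$ is a uniformizer of $\cO'$ too. So a counterterm at $\cO$ is a counterterm at $\cO'$.

\hd{3.2. Discs.} Let $E$ be a complete, algebraically closed, non-trivially valued field with a frame in coordinates $u_1,\ldots,u_{d-1}$. We shall obtain such fields as completed algebraic closures. A frame extends to these with the same radii. Indeed, in residue characteristic zero a finite extension of a complete field is an unramified extension followed by radical ones, and both kinds preserve the bound on a derivation.

A {\em disc} is a closed disc $B=B(a,r)$ in a variable $y$, with $r\in|E^\times|$. Let $\cO(B)$ be its Tate algebra and $|\ |_B$ the Gauss norm. The coordinates $(u,w)$, $w=y-a$, with radius $r$ for $w$, form the {\em frame of $B$}. Different centres give equivalent frames. We fix a centre for each disc and denote the corresponding chart by $g_B$. The base chart $1$ is that of $(u,y)$. The charts $g_B$ have coefficients in $E$, so they are regular everywhere.

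For a meromorphic function $f$, let $\pol_Bf$ be the sum of its principal parts at the points of $B$. If $B'\subset B$ have ratio of radii $t\leq1$, Weierstrass division gives
\begin{equation}\label{pol}
|\pol_{B'}f|_B\leq t\,|f|_{B'}.
\end{equation}

Let $\pi$ be regular on $B$. The coordinates of $B$, with all radii multiplied by $t$, form a frame for $|\ |_{B'}$. The passage from this frame to that of $B'$ has coefficients bounded by $t^{-N}$. So for a pivot chart formed in the coordinates of $B$, \eqref{pivot} gives
\begin{equation}\label{transfer}
\sz{D_I}_{B'}\leq(L/t)^N,\qquad \df_{B'}(D_I)\leq(L/t)^N\frac{\|\pi^{\ell+1}\|_B}{\|\pi^\ell\|_B},
\qquad\text{where }L=\max_{j\leq \ell}\frac{\|\pi^j\|_B}{\|p_j\|_B}\,\frac{|p_j|_B}{|p_j|_{B'}}.
\end{equation}

Now let $\pi$ be regular on a disc $B_0$. For each disc $B\subset B_0$ choose a maximal Darboux chart $D_B$ in the frame of $B$.

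\hd{3.2.1. Lemma.} {\em
\begin{itemize}
\item[(i)] There is a constant $C$, depending on $\pi$ and $B_0$, such that $\sz{D_B}_{B'}\leq t^{-C}$ whenever $B'\subset B\subset B_0$ and $t$ is the ratio of the radii of $B'$ and $B$.
\item[(ii)] If $\|\pi\|_B>\|\pi\|_{B_0}$, then $D_B$ is regular on $B$.
\end{itemize}}

\begin{proof}
Use the centre of $B$ as the centre of $B_0$ too. On a disc of radius $r$ with this centre, the weight of a monomial containing $w^k$ is proportional to $r^{k-1}$ if it contains $\psi_w$, and to $r^k$ otherwise.

(i) On $B_0$ each non-zero $\pi^j$ is a polynomial of degree at most $m$ in $w$, up to terms of smaller norm. The number $m$ does not depend on the centre. By the description of weights, the same holds on $B$. So a maximal pivot $p$ has at most $m$ zeros in $B$, and $|p|_{B'}\geq t^m|p|_B$. Apply \eqref{transfer}.

(ii) All norms are taken on $B$. Only monomials with $k=0$ containing $\psi_w$ grow as $r$ decreases. Hence $\pi=\psi_w\sum v_i\psi_i$ up to smaller terms, with $v_i\in E$. For a suitable $i$ the Hamiltonian vector field $V$ of $u_i$ equals $\pm v_i\psi_w$ up to smaller terms, and $\|V\|=\rho_i\|\pi\|$.

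Let $P=\pi^j\neq0$, $j\geq1$. Since $\|\pi^2\|<\|\pi\|^2$, we have $\|\pi^{j+1}\|<\|\pi\|\,\|P\|$ by \S2.4. The product $VP$ is a rational multiple of $\p\pi^{j+1}/\p\psi_i$. Therefore $\|\psi_wP\|<\|\psi_w\|\,\|P\|$. Now $[V,P]=0$, and
$$
[v_i\psi_w,P]=\pm v_i\p_wP\pm\sum_{k<d}(\p_kv_i)\frac{\p}{\p\psi_k}(\psi_wP).
$$
It follows that $r\|\p_wP\|<\|P\|$. Thus $P$ is independent of $w$ up to smaller terms, and its maximal coefficients have no zeros in $B$.
\end{proof}

{\bf 3.3. The disc estimate.} Every point of $B_0$ is a divisor of the fraction field of $\cO(B_0)$. Adding principal parts, we find a function $h$ which is a counterterm at all these points. For a chart $g$ and a disc $B\subset B_0$ put
$$
e_B(g)=\pol_B\bigl(\Theta(g,D_B)-h\bigr),\qquad e_B=e_B(g_B).
$$
The function $\Theta(g,D_B)-h$ is regular at every point where $g$ and $D_B$ are regular.

We need one observation about an invariant point $a$. For small $r$ the norm of each Pfaffian in the frame of $B(a,r)$ is a monomial in $r$. So one sequence $I$ is maximal both for all small $B(a,r)$ and for the logarithmic frame at $a$. Its pivots have no zeros near $a$ except possibly $a$ itself. Hence, if $g_a$ is the chart of $(u,y-a)$ and $r$ is small,
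\begin{equation}\label{small}
(g_a,D_I)\text{ is admissible at every point of }B(a,r),\qquad\sz{D_I}_{B(a,r)}=1.
\end{equation}

\hd{3.3.1. Proposition.} {\em For every disc $B\subset B_0$ one has $|e_B|_B\leq\|\pi\|_B^{n-1}$.}

\begin{proof}
It suffices to treat $B_0$. Put $\mu=\|\pi\|_{B_0}$, and fix $\lambda<1$ in $|E^\times|$. Call a disc $B$ {\em terminal} if $|e_B|_B\leq\mu^{n-1}$. By Lemma 3.2.1(ii), a non-terminal disc has $\|\pi\|_B\leq\mu$.

Build a tree with root $B_0$. Terminal discs are leaves. The children of a non-terminal disc $B$ of radius $r$ are the distinct discs of radius $\lambda r$ around the zeros in $B$ of the pivots of $D_B$. There are finitely many children, they are disjoint, and
\begin{equation}\label{tel}
e_B=\sum_{B'}\Bigl(e_{B'}+\pol_{B'}\bigl(H(g_B,D_B,D_{B'})-H(g_B,g_{B'},D_{B'})\bigr)\Bigr).
\end{equation}
Here we used \eqref{T1}, \eqref{T2} and the regularity of $H(1,g_B,g_{B'})$. We have $\|\pi\|_{B'}\leq\mu/\lambda$. By Lemmas 2.3.1 and 3.2.1(i), both $H$-terms have norm at most $\lambda^{-C'}\mu^{n-1}$ on $B'$, with $C'$ independent of $B$ and $\lambda$.

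The tree is finite. Otherwise it has an infinite branch, which shrinks to a point $a$. The norms $\|\pi\|_B$ stay bounded along it, so $a$ is invariant. For small $B$ on the branch, \eqref{small} gives $e_B=\pol_B(\Theta(g_B,D_B)-\Theta(g_a,D_I))$. All four charts here have size $1$ on $B$. So $B$ is terminal by \eqref{T1}, \eqref{T2} and Lemma 2.3.1, which is a contradiction.

Summing \eqref{tel} over the tree and using \eqref{pol}, we get $|e_{B_0}|_{B_0}\leq\lambda^{-C'}\mu^{n-1}$. Now let $\lambda\to1$.
\end{proof}

\section{Polynomial, formal and analytic Poisson structures}

{\bf 4.1. Global counterterms.} Let $R$ be a regular Noetherian domain over a field $k$ of characteristic zero, with $d$ coordinates whose derivations are $k$-linear. Assume that every maximal ideal has height $d$ and residue field finite over $k$. Let $K$ be the fraction field of $R$.

The Jacobian criterion holds in $R$: for each prime $\fp$, the gradients of the elements of $\fp$ have rank $\operatorname{ht}\fp$ modulo $\fp$ \cite[\S30]{Ma}. In particular $R_\fp$ is a divisor if $\operatorname{ht}\fp=1$.

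\hd{4.1.1. Theorem.} {\em Let $\pi$ be a Poisson bivector over $R$ and $D_0$ a Darboux pivot chart. There is $h\in K$, unique modulo $R$, which is a counterterm at all primes of height one. The vector field $Y=X(1,D_0)+d_\pi h$ has coefficients in $R$ and satisfies $d_\pi Y=Q_\gamma(\pi)$.}

\begin{proof}
Uniqueness of $h$ and regularity of $Y$ follow from Lemma 3.1.1, since $R$ is normal. Let $h_\fp\in K/R_\fp$ be the prescribed classes. They vanish unless $\fp$ contains a pivot. The Cousin complex
$$
0\to R\to K\to\bigoplus_{\operatorname{ht}\fp=1}K/R_\fp\to\bigoplus_{\operatorname{ht}\fq=2}H^2_\fq(R_\fq)\to\cdots
$$
of a regular ring is exact \cite{Sh}. So we must show that the image $o\in H^2_\fq(R_\fq)$ of $(h_\fp)$ vanishes for each $\fq$. Equivalently, some element of $K$ must be a counterterm at all height one primes $\fp\subset\fq$. Replace $R$ by $R_\fq$ and suppose that $o\neq0$.

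\smallskip
{\em Step 1: $\{R,\fq\}\subset\fq$ and $\{\fq,\fq\}\subset\fq^2$.} Derivations act on the Cousin complex. For $f\in R$ we have $\{f,h_\fp\}\equiv\pm Y_0(f)$ modulo $R_\fp$ for all $\fp$, by Lemma 3.1.1. Hence $\{f,o\}=0$. So Hamiltonian vector fields preserve the annihilator of $o$, and therefore its radical $\fq$.

Thus $\fq/\fq^2$ is a two-dimensional Lie algebra over $R/\fq$. If it is not abelian, there are generators $s,y$ of $\fq$ with $\{s,y\}\equiv y$ modulo $\fq^2$. Filter $H^2_\fq(R)$ by the annihilators of the powers of $\fq$. The associated graded space has the basis $s^{-i}y^{-j}$, $i,j\geq1$, over $R/\fq$. The derivation $\{s,\ \}$ acts on it linearly, with eigenvalues $-j$. So it is injective, contrary to $\{s,o\}=0$.

\smallskip
{\em Step 2: choice of a frame.} Complete generators $s,y$ of $\fq$ to coordinates on $R$. Take the absolute value given by the $\fq$-adic order, with radius $|s|$ for $s,y$ and radius $1$ for the other coordinates. By Step 1, $\|\pi\|\leq1$.

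A regular change of the base chart, or a change of $D_0$, shifts all $h_\fp$ by one element of $K$ and so preserves $o$. We may thus take these coordinates as base coordinates, and take $D_0$ maximal. Let $f$ be a power of the product of its pivots which kills all $h_\fp$, and let $m$ be the order of $f$. After a $\Q$-linear change of $s,y$, the leading form of $f$ contains $y^m$. This change preserves the base chart and the equality $\sz{D_0}=1$. Now $s\nmid f$, so $h_{(s)}=0$. The Chinese remainder theorem in the Dedekind ring $R[1/s]$ gives a function
$$
h'=\frac{b}{s^lf},\qquad b\in R,
$$
which is a counterterm at every $\fp\neq(s)$.

\smallskip
{\em Step 3: the estimate.} The completion of $R$ is $\kappa[[s,y]]$, where $\kappa=\ker\p_s\cap\ker\p_y$. Let $E$ be the completed algebraic closure of $\kappa((s))$, and let $B=B(0,|s|)$. Then $\kappa[[s,y]]\subset\cO(B)$, and the frame of $B$ extends that of Step 2. Each point of $B$ lies over a prime of $R[1/s]$, so $h'$ is a counterterm there. By Lemma 2.3.1, $|\Theta(1,D_B)|_B\leq1$. Proposition 3.3.1 now gives $|\pol_Bh'|_B\leq1$.

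Let $W$ be the Weierstrass polynomial of $f$ in $y$. It has degree $m$, its roots lie in $B$, and $|W|_B=|s|^m$. By Weierstrass division $b/f=q+v/W$, with $q\in\kappa[[s,y]]$ and $v\in\kappa[[s]][y]$ of degree less than $m$. Then $\pol_Bh'=s^{-l}v/W$, so $|s^{-l}v|_B\leq|s|^m$. This forces $s^l$ to divide $v$.

Hence $b$ lies in the ideal $(s^l,f)$ of the completion, and so in the same ideal of $R$. Write $b=s^lb_1+fb_2$. Then $b_1/f$ is a counterterm at every $\fp$, including $(s)$. Thus $o=0$.
\end{proof}

{\bf 4.1.2. Remarks.} (i) The function $h$ is a counterterm at every divisor $\cO\supset R$ of any larger field with the same coordinates. Indeed, the gradients of elements of $w\cO$ are proportional modulo $w$. So $R\cap w\cO$ has height at most one, by the Jacobian criterion. Height one is covered by \S3.1, and in height zero $K\subset\cO$.

(ii) If $\pi$ does not contain $\psi_i$, neither does $Y$. This variable then occurs neither in $S$, nor in $D_0$, nor in $d_\pi K$.

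\hd{4.2. Examples.} Polynomial rings, power series rings and Tate algebras satisfy the assumptions of \S4.1. So does the ring of real analytic germs along a closed ball, which is Noetherian by \cite{Fr}. If $R$ satisfies them, so does $R[[\hbar]]$, with $\hbar$ as one more coordinate.

\hd{4.2.1. Corollary.} {\em Let $\pi=\pi_0+\hbar\pi_1+\cdots$ be a Poisson bivector on $\R^d$ with polynomial, formal or real analytic coefficients. Then $Q_\gamma(\pi)=[\pi,Y]$ for a power series $Y$ in $\hbar$ of vector fields on $\R^d$ of the same class.}

\begin{proof}
The first two cases follow from Theorem 4.1.1 and Remark 4.1.2(ii). In the analytic case, use one pivot chart $D_0$ and let $h_j$ be a counterterm on the closed ball of radius $j$. By Remark 4.1.2(i), $h_{j+1}-h_j$ is regular on that ball. The first cohomology of the sheaf of analytic functions on $\R^d$ vanishes \cite{Ca}. So we can change the $h_j$ by regular functions, in each order of $\hbar$, to make them agree on the open balls. The corresponding vector fields glue.
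\end{proof}

\section{Smooth Poisson structures}

The Taylor series of a smooth bivector converges on infinitesimal polydiscs, where Theorem 4.1.1 applies. To glue the solutions we must know that counterterms vary continuously, even when the rank of $\pi$ jumps.

\hd{5.1. Charts with small defect.} We return to the setting of \S3.3. For any charts $A,A'$, formula \eqref{T2}, Lemma 2.3.1 and Proposition 3.3.1 give
\begin{align}
|e_B(A)+\pol_BH(1,g_B,A)|_B&\leq\sz A_B^N\,\|\pi\|_B^{n-1},\label{E1}\\
|e_B(A)-e_B(A')-\pol_BH(1,A,A')|_B&\leq|H(A,A',D_B)|_B.\label{E2}
\end{align}
The right side of \eqref{E2} is small when $A$ and $A'$ have bounded size and small defect.

\hd{5.1.1. Lemma.} {\em For $L\geq2$ and $\eta>0$ there is $\varepsilon>0$, independent of $E$ and $\pi$, with the following property. Suppose that the radii of the frame of $B_0$ lie in $[1/L,L]$, that $\|\pi\|_{B_0}\leq L$, and that $\|\pi^{\ell+1}\|_{B_0}\leq\varepsilon$. Let $B_1,\ldots,B_m$, $m\geq0$, be disjoint proper subdiscs of one radius, at least $1/L$. Let $A$ be a pivot chart in the coordinates of $B_0$ whose $\ell$ pivots have absolute value at least $1/L$ outside these subdiscs. Then}
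$$
\Bigl|e_{B_0}(A)-\sum_{i=1}^me_{B_i}(A)\Bigr|_{B_0}\leq\eta.
$$

\begin{proof}
Let $\delta<1/L$ be small. Choose $\lambda\in(1/2,1)$ with $\lambda^{-C}\leq2$, for $C$ as in Lemma 3.2.1, and such that the ratio of the radii of $B_i$ and $B_0$ is a power of $\lambda$. Build a tree with root $B_0$. The children of a disc $B$ of radius $r$ are its subdiscs of radius $\lambda r$ containing either a zero of a pivot of $D_B$ or one of $B_1,\ldots,B_m$. Stop at $B_1,\ldots,B_m$ and at discs of radius at most $\delta$. At every other node \eqref{T1} gives
$$
e_B(A)=\sum_{B'}\bigl(e_{B'}(A)+\pol_{B'}H(A,D_B,D_{B'})\bigr).
$$
The pivots of $A$ have Gauss norm at least $1/L$ at each node, and $\sz{D_B}_{B'}\leq2$. By \eqref{transfer} and Lemma 2.3.1, each $H$-term is at most $\varepsilon(L/\delta)^N$.

Consider a leaf $B=B(a,r)$ with $\delta/2<r\leq\delta$. The chart $A$ is regular on it. If $\|\pi\|_B>L$, then $D_B$ is regular too, and $e_B(A)=0$. So assume that $\|\pi\|_B\leq L$.

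There is $\Lambda=L^N$ such that $\|\pi^j\|\leq\Lambda$ and $\|\pi^j(a)\|\geq1/\Lambda$ for $j\leq\ell$, in the frame of $B_0$ centred at $a$. Here $\pi(a)$ is the value at $y=a$. We may assume that $2\Lambda^2\delta$ is less than the radius of $B_0$. Measure coefficients by $|\ |_B$, but give $\psi_w$ the weight $1/(2\Lambda^2r)$. In this norm
$$
\|\pi^j(a)\|\geq1/\Lambda,\qquad\|\pi^j-\pi^j(a)\|\leq1/(2\Lambda).
$$
Choose a sequence of length $2\ell$ which is maximal for $\pi(a)$ in this norm. Its pivots have no zeros in $B$, and they are maximal in the frame of $B$ up to the factor $2\Lambda^2$. The associated chart $A'$ is therefore regular on $B$, of size at most $L^N$, and of defect at most $\varepsilon(L/\delta)^N$.

The functions $H(1,g_B,A')$ and $H(1,A,A')$ have no poles in $B$. So \eqref{E1} for $A'$, together with \eqref{E2} and \eqref{pol}, gives
$$
|e_B(A)|_{B_0}\leq\delta L^N+\varepsilon(L/\delta)^N.
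$$
By the ultrametric inequality the same bound holds for the whole difference in the statement. Choose first $\delta$ and then $\varepsilon$.
\end{proof}

{\bf 5.2. Infinitesimal polydiscs.} Let $\pi=\pi_0+\hbar\pi_1+\cdots$ be a smooth Poisson bivector on $\R^d$, possibly complex. We treat $\hbar$ as an extra coordinate. Let $\cJ$ be the set of pairs $i=(k,x)$ with $k\geq1$, $x\in2^{-k}\Z^d$ and $|x|\leq R_k$. We let $R_k$ increase to infinity so slowly that each derivative of each $\pi_j$ is bounded by $2^{o(k)}$ on the ball of radius $R_k+1$.

Let $\cA$ be the ring of functions $c:\cJ\to\C$ bounded by $2^{O(k)}$. Let $\Omega$ be the compact, totally disconnected space of non-principal ultrafilters on $\cJ$. For $\omega\in\Omega$ put
$$
|c|_\omega=\lim_\omega|c(k,x)|^{1/k}.
$$
This is a multiplicative ultrametric seminorm, and it is continuous in $\omega$. The quotient of $\cA$ by its kernel is a field with value group $\R_{>0}$. Let $F_\omega$ be its completion.

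Let $T_\omega$ be the Tate algebra over $F_\omega$ of the polydisc in $d+1$ variables with all radii $1/2=|2^{-k}|_\omega$. We use its Gauss frame. The Taylor series of $\pi$ at the points $(x,0)$ define a Poisson bivector $\pi_\omega$ over $T_\omega$. Its Taylor coefficients have absolute value at most one, so $\|\pi_\omega\|\leq4$.

An {\em expression} is a ratio of two polynomials over $\cA$ in the coordinates and in the derivatives of the coefficients of $\pi$. Its Gauss norm is continuous in $\omega$ wherever the denominator is non-zero, because the series converge uniformly in $\omega$.

For each $\omega$ let $D_0$ be the maximal Darboux chart with the lexicographically first sequence of indices. Let $h$ be its counterterm from Theorem 4.1.1. A pivot chart $A$ in the standard coordinates and a function $f\in\operatorname{Frac}T_\omega$ form an {\em $\eta$-solution at $\omega$} if
$$
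\sz A\leq2,\qquad\df(A)\leq\eta,\qquad\operatorname{dist}\bigl(f+H(1,A,D_0)-h,\ T_\omega\bigr)\leq\eta.
$$

The last condition can be tested on discs. Single out a coordinate $y$ and call the others $u$. Let $E_\omega$ be the completed algebraic closure of $F_\omega(u)$ with its Gauss norm, and let $B_0=B(0,1/2)$ over $E_\omega$. For $\varphi\in\operatorname{Frac}T_\omega$ we have
\begin{equation}\label{dist}
\operatorname{dist}(\varphi,T_\omega)\leq\max_y|\pol_{B_0}\varphi|_{B_0},
\end{equation}
where the maximum is over the $d+1$ choices of $y$. Indeed, the distance is attained, because ideals in a Tate algebra are strictly closed \cite[\S5.2.7]{BGR}. If it is non-zero, subtract a nearest element and rescale. We may then assume that the polydisc has radii one, that $|\varphi|=1$, and that the reduction of $\varphi$ is not a polynomial. Its reduced denominator involves some coordinate $y$, and for this coordinate the polar part has norm one.

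\hd{5.2.1. Proposition.} {\em For every $\omega$ and $\eta>0$ there are a sequence $I$ and an expression $f$ such that $(D_I,f)$ is an $\eta$-solution at all $\omega'$ near $\omega$.}

\begin{proof}
Let $I$ be the sequence defining $D_0$ at $\omega$. Let $2\ell$ be its length and $\Delta$ the product of its pivots. Put $A=D_I$. As $\omega'\to\omega$ we have $\|\pi_{\omega'}^{\ell+1}\|\to0$. By \eqref{pivot}, $\sz A\to1$ and $\df(A)\to0$. At $\omega$ the counterterm has the form $b/\Delta^l$. We obtain $f$ by replacing $b$ with a sufficiently close polynomial over $\cA$. By \eqref{dist} it is enough to show, for each choice of $y$ and with $D_{B_0}=D_0$, that near $\omega$
\begin{equation}\label{goal}
|e_{B_0}(A)+\pol_{B_0}f|_{B_0}\leq\eta.
\end{equation}

{\em Step 1: finitely many inequalities at $\omega$.} Let $a$ run over the zeros of $\Delta$ in $B_0$, with multiplicities $m_a$. Put $B_a=B(a,\delta)$ with $\delta$ small. By \eqref{small} and the proof of Lemma 3.1.1, there is a pivot chart $A_a$ in the coordinates $(u,y-a)$ such that $(g_a,A_a)$ is admissible throughout $B_a$. Let us say that $a$ is of the first kind if it is invariant, and of the second kind otherwise. If $f$ is close enough to $h$, the following hold.
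\begin{itemize}
\item[(1)] $|f-H(1,g_a,A_a)-H(1,A_a,A)-q_a|_{B_a}<\eta$ for some polynomial $q_a\in E_\omega[y]$.
\item[(2)] For $a$ of the first kind, $\|\pi\|_{B_a}<5$, $\sz{A_a}_{B_a}<2$, and the pivots of $A_a$ are non-zero.
\item[(3)] For $a$ of the second kind, every pivot $p$ of $A_a$ satisfies $|p-p(a)|_{B_a}<|p(a)|$.
\item[(4)] The points $a$ are at mutual distances greater than $\delta$. There are $c\in E_\omega$ and $U\in E_\omega[y]$ with $|U-1|_{B_0}<1$ and $|\Delta-cU\prod(y-a)^{m_a}|_{B_0}<|c|\delta^{\sum m_a}$.
\end{itemize}
In (1) we used Remark 4.1.2(i), and in (4) the Weierstrass preparation theorem.

\smallskip
{\em Step 2: they persist near $\omega$.} The conditions are strict inequalities involving finitely many parameters from $E_\omega$: the points $a$, the constant $c$, and the coefficients of $U$ and $q_a$. They survive small changes of these parameters, with each $a$ keeping its kind as a label.

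Let $\cA(u)$ be the ring of ratios of polynomials in $u$ over $\cA$ with denominators non-zero at $\omega$. By Krasner's lemma we can move all the parameters into $\cA(u)[\vartheta]$. Here $\vartheta$ is a root of a monic polynomial over $\cA(u)$ which is irreducible over the completion of $F_\omega(u)$. The derivatives of $\vartheta$ lie in the same ring.

For $\omega'$ near $\omega$ choose any root of this polynomial in $E_{\omega'}$. Let $z\in\cA(u)[\vartheta]$. The coefficients of its characteristic polynomial have absolute values continuous in $\omega'$. At $\omega$ all roots of the characteristic polynomial have absolute value $|z|_\omega$. So the Newton polygon shows that $|z|_{\omega'}\to|z|_\omega$, whichever roots are chosen.

The series for $\pi$ and its derivatives converge uniformly on $|y|\leq3/4$. Therefore all the norms in (1)--(4) are continuous at $\omega$, and the conditions hold nearby. The pivots of $A$ and $A_a$ have Gauss norms on $B_a$ bounded away from zero. So these charts have bounded size on $B_a$, and their defects there tend to zero.

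\smallskip
{\em Step 3: the estimate at $\omega'$.} Write $\approx$ for equality up to an error of norm at most $\eta$ on $B_0$, for $\omega'$ close to $\omega$. Each $B_a$ is now either contained in $B_0$ or disjoint from it. We discard the latter discs. By (4) the pivots of $A$ are uniformly bounded below outside the $B_a$. Lemma 5.1.1 and \eqref{E2} give
$$
e_{B_0}(A)\approx\sum_ae_{B_a}(A)\approx\sum_a\bigl(e_{B_a}(A_a)-\pol_{B_a}H(1,A_a,A)\bigr).
$$

We claim that $e_{B_a}(A_a)\approx-\pol_{B_a}H(1,g_a,A_a)$. For $a$ of the first kind, \eqref{E1}, \eqref{pol} and condition (2) bound the error by $2^N\delta$. This is at most $\eta$ if $\delta$ was chosen small enough in Step 1. For $a$ of the second kind the right side is zero by condition (3). The left side then tends to zero, by Lemma 5.1.1 applied to $B_a$ with no subdiscs.

Condition (1) now gives $e_{B_0}(A)\approx-\sum_a\pol_{B_a}f=-\pol_{B_0}f$, which is \eqref{goal}.
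\end{proof}

{\bf 5.3. Gluing.} We can now return to ordinary functions.

\hd{5.3.1. Theorem.} {\em Corollary 4.2.1 also holds for smooth coefficients.}

\begin{proof}
{\em Step 1: comparison of solutions.} For $\eta$-solutions $(A,f)$ and $(A',f')$ at $\omega$ put
$$
Y_A=X(1,A)+d_\pi f,\qquad t_{AA'}=f'-f-H(1,A,A').
$$
By \eqref{stokes},
$$
Y_{A'}-Y_A-d_\pi t_{AA'}=X(A,A'),\qquad t_{AA'}+t_{A'A''}-t_{AA''}=-H(A,A',A'').
$$
The right sides are at most $2^N\eta$, by Lemma 2.3.1. Take the exact solution $(D_0,h)$ as the last member in these identities. We see that $t_{AA'}$ is within $2^N\eta$ of $T_\omega$. We also see that $Y_A$ is within $2^N\eta$ of a regular solution of $d_\pi Y=Q_\gamma(\pi)$. As in Remark 4.1.2(ii), $Y_A$ does not contain $\psi_\hbar$.

\smallskip
{\em Step 2: local polynomial solutions.} Fix $M$, and take $\eta$ much smaller than $2^{-M}$. By Proposition 5.2.1 and compactness, $\Omega$ has a finite clopen partition with one $\eta$-solution on each part. It comes from a finite partition of $\cJ$. We thus get a family, indexed by $\cJ$, which is an $\eta$-solution at every $\omega$.

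Call $j$ a {\em neighbour} of $i=(k,x)$ if $j=\nu(i)=(k+e,x+2^{-k}v)$ with $e\in\{0,1\}$, $v\in2^{-e}\Z^d$ and $|v|_\infty\leq4$. There are finitely many such partially defined maps $\nu$, and they are injective. Each identifies $F_{\nu(\omega)}$ with $F_\omega$. By Taylor's formula, translation by $2^{-k}v$ then identifies $(T_{\nu(\omega)},\pi_{\nu(\omega)})$ with $(T_\omega,\pi_\omega)$. Our constructions commute with translations. So Step 1 applies to the solutions attached to neighbouring indices.

At each $\omega$ approximate $Y_A$ and $t_{AA'}$ by polynomials over $\cA$. The approximations persist near $\omega$, and we use compactness again. We obtain polynomial vector fields $Y_i$ without $\psi_\hbar$, and polynomials $t_{ij}$ for neighbours. They have bounded degrees and coefficients of size $2^{O(k)}$. The errors
\begin{equation}\label{err}
d_\pi Y_i-Q_\gamma(\pi),\qquad Y_j-Y_i-d_\pi t_{ij},\qquad t_{ij}+t_{jl}-t_{il}
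\end{equation}
have coefficients of Gauss norm less than $2^{-M}$ at every $\omega$. The same construction compares the families chosen for $M$ and for $M+1$.

The errors \eqref{err} are power series in $\hbar$ with ordinary smooth coefficients. For each $s$, their derivatives of order $s$ at $(x,0)$ are at most $2^{-(M-s)k}$ for large $k$. Otherwise some ultrafilter would violate the bound on the Gauss norm. Their derivatives of all orders are $O(2^{M'k})$ near $x$, with $M'$ independent of the order. By Taylor's formula, the derivatives of order $s$ are therefore $O(2^{-(M-s)k})$ on the whole cube of radius $4\cdot2^{-k}$ about $x$.

Now use at level $k$ the family for $M=M(k)$, where $M(k)$ tends to infinity sufficiently slowly, in steps of at most one. The errors \eqref{err} become {\em negligible}: every derivative of every coefficient decays faster than all powers of $2^{-k}$, uniformly on compact sets. We write $\sim$ for equality up to negligible terms.

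\smallskip
{\em Step 3: passage to the limit.} At level $k$ take the partition of unity $\chi_i$ obtained by translating and rescaling one function. We take $\chi_i$ supported in the cube of radius $2^{-k}$ about $x$. Multiplication by $\chi_i$ preserves negligible terms. With $i,j$ at level $k$ and $j'$ at level $k+1$, put
$$
V_k=\sum_i\chi_i\Bigl(Y_i+d_\pi\sum_j\chi_jt_{ij}\Bigr),\qquad\varphi_k=\sum_{j,j'}\chi_j\chi_{j'}t_{jj'}.
$$
By \eqref{err}, the terms in parentheses agree on overlaps up to negligible terms. Hence $d_\pi V_k\sim Q_\gamma(\pi)$. For $i'$ at level $k+1$ we have $t_{ii'}+t_{i'j'}-t_{ij}\sim t_{jj'}$ on overlaps. Hence $V_{k+1}-V_k\sim d_\pi\varphi_k$.

It follows that $V_k-d_\pi\sum_{l<k}\varphi_l$ converges in the $C^\infty$ topology, in each order of $\hbar$. Its limit $Y$ satisfies $d_\pi Y=Q_\gamma(\pi)$. If $\pi$ is real, take the real part of $Y$.
\end{proof}

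\section{From flows to automorphisms}

{\bf 6.1. Proof of the Main Theorem.} The map $H^0(\GC)\to H^0(\dfGC)$ is an isomorphism \cite{Wi1,DR}, and both complexes are defined over $\Q$. A coboundary $\delta\beta$ gives a flow proportional to $[\pi,\Phi_\beta(\pi,\ldots,\pi)]$. So (i) follows from Corollary 4.2.1 and Theorem 5.3.1.

A universal automorphism is $F=\exp\gamma$, where $\gamma$ is a series of degree zero cocycles. Write $\alpha=\hbar\pi$. For a cocycle $\gamma_n\in\GC$ with $n+1$ vertices, the same two results give $Q_{\gamma_n}(\alpha)=[\alpha,\hbar^nY_n]$. Sum over $n$ and add the contributions of coboundaries. We find that the curve $\alpha_s=\exp(s\gamma)(\alpha)$ has initial velocity $[\alpha,Y]$, with $Y$ divisible by $\hbar$.

Let $G_s$ be the tangent map of $\exp(s\gamma)$ at $\alpha$. It intertwines $[\alpha,\ ]$ with $[\alpha_s,\ ]$, so
$$
\dot\alpha_s=G_s[\alpha,Y]=[\alpha_s,G_sY].
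$$
The vector field $G_sY$ is divisible by $\hbar$, and it is polynomial in $s$ modulo each power of $\hbar$. Integrating this equation from $0$ to $1$ proves (ii). \hfill$\Box$

\hd{6.2. Proof of Corollary 1.1.2.} By Dolgushev's theorem \cite{Do}, any two stable formality morphisms become homotopic after one of them is composed with a universal automorphism. Homotopic morphisms send gauge equivalent Maurer--Cartan elements to equivalent star products. Now apply part (ii) of the Main Theorem. \hfill$\Box$

\bigskip
\begin{center}{\sc Appendix: Wheels and exotic automorphisms in a fixed dimension}\end{center}

\hd{Proof of Theorem 1.1.3(i).} The wheel computation below is of the kind used in \cite{Ko2,Me,DRW}; we apply it to a trivector. Call four of the coordinates $t,x_1,x_2,x_3$, and put
$$
\alpha=\hbar\,\psi_t(x_1\psi_1+x_2\psi_2-2x_3\psi_3),\qquad\beta_f=f(t)\,\psi_1\psi_2\psi_3.
$$
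Then $[\alpha,\alpha]=0$, and $[\alpha,\beta_f]=0$ because $1+1-2=0$. Let $\Lambda(\beta)$ be the coefficient of $\psi_1\psi_2\psi_3$ in a trivector $\beta$, restricted to $x_1=x_2=x_3=0$. Every term of a coboundary is divisible by $\psi_t$ or by one of $x_1,x_2,x_3$. So $\Lambda$ vanishes on coboundaries, while $\Lambda(\beta_f)=f$.

Let $\gamma_n$ be the part of $\gamma$ with $n+1$ vertices. We have $Q_{\gamma_n}(\alpha)=0$, because $n+1$ linear bivectors cannot absorb $2n$ derivatives. So the flow fixes $\alpha$.

Now consider $\Phi_{\gamma_n}(\alpha,\ldots,\alpha,\beta_f)$. Since $\alpha$ is cubic in $(x,\psi)$, every vertex carrying it is trivalent. One of its edges differentiates $\psi_t$, and this edge must end at the vertex carrying $\beta_f$. That vertex has valence $4n-3n=n$, so the remaining edges form cycles. As there is no cut vertex, the graph is a wheel.

A wheel is non-zero in $\GC$ only for odd $n$, and then its reflections permute the edges evenly. So the two orientations of the rim contribute equally. Each gives the trace $1+1+(-2)^n\neq0$, up to sign. Hence the tangent map of $\exp\gamma$ at $\alpha$ sends $\beta_f$ to $\beta_{Pf}$, where
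$$
P=\exp\Bigl(\sum_{n\geq3}c_n\hbar^n\p_t^n\Bigr)
$$
and $c_n$ is a non-zero multiple of the coefficient of the $n$-wheel in $\gamma$.

Suppose that $\exp\gamma$ is homotopic to the identity. Twist the homotopy by $\alpha$. This shows that the tangent map agrees in cohomology with $e^{\mathrm{ad}Z}$, for a vector field $Z$ divisible by $\hbar$. Applying $\Lambda$ gives $Pf=J\,\phi(f)$, with $J$ a fixed function and $\phi$ an algebra homomorphism. From $P1=1$ and $Pt=t$ we get $J=1$ and $\phi(t)=t$. So $P$ fixes all polynomials, and all $c_n$ vanish. This contradicts the hypothesis. \hfill$\Box$

\hd{Proof of Theorem 1.1.3(ii).} For $\gamma$ with $n+1$ vertices, the operation $\Phi_\gamma$ on $\R^d$ is determined by the form $c$ of \S2.2. This is a graded polynomial in Taylor coefficients, of total order $4n$. The number $a_m$ of Taylor coefficients of order $m$ grows polynomially in $m$. So $\prod_m(1-z^m)^{-a_m}$ converges for $|z|<1$, and the space of such polynomials has dimension $e^{o(n)}$.

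On the other hand, $H^0(\GC)\cong\mathfrak{grt}_1$ contains a free Lie algebra with one generator in each odd weight $n\geq3$ \cite{Wi1,Br}. Its dimension in weight $n$ therefore grows exponentially. For large $n$, the map $\gamma\mapsto c$ has a non-zero kernel on any space of representatives of the cohomology. \hfill$\Box$

\end{document}
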